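\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Db}{\mathrm{D}^b}
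\newcommand{\SLF}{\mathit{Coh}^{(SLF)}_{X,\gamma}}
\newcommand{\RG}{R\underline{\Gamma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Modular compactifications of slope-polystable bundles]
{Uniqueness and non-existence of modular compactifications for
slope-polystable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the compactifications of the moduli of slope-polystable vector
bundles by open substacks of the stack of complexes which have proper good
moduli spaces and are compatible with direct sums. On a smooth projective
surface in characteristic zero there is exactly one, the Bridgeland model of the
Donaldson--Uhlenbeck compactification. On a smooth projective variety of
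dimension at least three there is none. In these dimensions we also show that no
Bridgeland stability condition makes all slope-stable bundles of a given slope
stable of the same phase.
\end{abstract}

\maketitle

\section{Introduction}

Slope-polystable vector bundles are the bundles which carry Hermitian
Yang--Mills connections, and on a curve they have projective moduli spaces. In
higher dimensions their moduli spaces need to be compactified. The
Gieseker--Maruyama space does not achieve this, since a direct sum of stable
bundles of equal slope need not be Gieseker-semistable. The spaces of
Donaldson--Uhlenbeck type \cite{Li93,GT17,GSTW21} do take all polystable bundles
into account. However, they retain the codimension two singularities of a limit
only as a cycle, and they are not constructed as moduli spaces of objects in a
category.

Following analytic work of Buchdahl and Schumacher \cite{BS22}, Pavel and Toma
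\cite{PT24} found the modular form of the open part. A semistable sheaf has
their property $(SLF)$ if it is an iterated extension of stable vector bundles
of equal slope. The sheaves of numerical class $\gamma$ with this property form
an open stack $\SLF$, which has a quasi-projective good moduli space
parameterizing the polystable bundles. On a surface this stack is compactified
by a stack of Bridgeland semistable complexes \cite[Section 5]{PT24}. The
stability condition lies on the vertical wall and depends only on the slope. Its
stable objects of the relevant phase are the stable bundles and the shifted
skyscraper sheaves $\cO_x[-1]$, see \cite{Huy08,LQ14,Taj23}. Tajakka
\cite{Taj23} showed that the resulting good moduli space is projective and in
bijection with the Uhlenbeck space.

No such compactification was known in higher dimensions. On threefolds the
stable locus can be compactified using polynomial stability conditions
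\cite{Bay09,Tod09,PTa25}, but these compare higher Chern classes, as Gieseker
stability does. Bridgeland stability conditions with proper moduli spaces are
now known to exist on all smooth complex projective varieties \cite{Li26,LLL26}.
One may therefore hope that some stability condition, or at least some open
stack of complexes, plays the role of the vertical wall. We prove that this
never happens.

Fix a slope $\mu\in\Q$. We call an open substack $\cU$ of Lieblich's stack of
complexes a \emph{modular compactification} if the stable bundles of slope $\mu$
are closed points of $\cU$, if $\cU$ is closed under direct sums and direct
summands, and if the part of $\cU$ of each numerical class has a proper good
moduli space (Definition \ref{def:compactification}). Such a stack contains all
the stacks $\SLF$ of slope $\mu$. We make no assumption on the complexes in the
boundary, and we do not ask that $\cU$ come from a stability condition or that
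its moduli spaces be projective.

\begin{thm}[Theorem \ref{thm:main}, Theorem \ref{thm:threefold}, Theorem
\ref{thm:Bridgeland}]\label{thm:intro}
Let $(X,H)$ be a polarized smooth projective variety of dimension $n\ge 2$ over
an algebraically closed field of characteristic zero, and let $\mu\in\Q$.
\begin{enumerate}
\item If $n=2$, the stack of semistable objects on the vertical wall is the only
modular compactification.
\item If $n\ge3$, there is no modular compactification.
\item If $n\ge3$, there is no Bridgeland stability condition on $\Db(X)$ for
which the slope-stable vector bundles of slope $\mu$ are all stable of the same
phase.
\item If $n=3$, there is a single class $\gamma$ of slope $\mu$ such that $\SLF$
is not contained in any open substack which consists of slope-semistable
complexes and has a proper good moduli space.
\end{enumerate}
\end{thm}

The slope-semistable complexes in (4) are introduced in Definition
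\ref{def:semistable}. They include the semistable torsion-free sheaves and their
derived duals, and on a surface they are exactly the objects of the stack in
(1). Statement (2) also excludes a compactification of the same kind for the
larger stacks of sheaves with reflexive Seshadri graduations studied in
\cite{PT24}. Statement (1) is in the spirit of the intrinsic characterization of
semistable bundles on curves by Wei{\ss}mann and Zhang \cite{WZ25}.

We deduce (1) and (2) from a statement on abelian subcategories of $\Db(X)$
which holds in every characteristic, Theorem \ref{thm:categories}. The first
ingredient is an existence result with the optimal bound on the slope:
\emph{every coherent sheaf $F$ with $\mu_{\min}(F)>\mu$ is a quotient of a
stable vector bundle of slope $\mu$} (Corollary \ref{cor:quotient}). It forces
the boundary objects to be slope-semistable complexes. Next we fix a smooth
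subvariety $Z$ of codimension two and construct, for every large $m$, a family
of stable bundles which bubbles off the sheaf $\cO_Z(m)$. Whichever limit is
chosen for this family, $\cO_Z(m)[-1]$ has to map to a boundary object. Finally
we show that when $\dim Z>0$, one boundary object which is singular along $Z$
bounds the twists $m$ for which this can happen, possibly after dualizing.

Two limitations should be pointed out. Statements (2) and (3) concern all
classes of slope $\mu$ together, as does the construction on surfaces. For one
class at a time we prove only (4), and we do not know whether (4) holds for
$n\ge4$ or for arbitrary complexes. Also, our results do not address
compactifications by objects other than complexes on $X$.

\section{Stable bundles with prescribed quotients}\label{sect:quotients}

Throughout, $X$ is a smooth projective variety of dimension $n\ge2$ over an
algebraically closed field $k$. The characteristic is arbitrary except in
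Section \ref{sect:stacks}. Replacing $H$ by a multiple only rescales slopes, so
we assume that $\cO(1)=\cO_X(H)$ is very ample. The slope of a torsion-free
sheaf is $\mu(E)=c_1(E)H^{n-1}/\rk(E)$, and a \emph{stable bundle} is a
slope-stable locally free sheaf. We write $\mu_{\min}(F)$ for the smallest slope
of a non-zero torsion-free quotient of $F$, with $\mu_{\min}(F)=+\infty$ if $F$
is torsion. The number $\mu\in\Q$ is fixed.

We begin on a curve, with a dimension count of the kind used for Lange's
conjecture \cite{RT99}.

\begin{lem}\label{lem:curve}
Let $C$ be a smooth projective curve of genus $g\ge2$, let $\lambda\in\Q$, and
let $F$ be a coherent sheaf on $C$ with $\mu_{\min}(F)>\lambda$. For every
sufficiently large $r$ with $r\lambda\in\Z$ and every line bundle $D$ of degree
$r\lambda$, the sheaf $F$ is a quotient of a stable bundle of rank $r$ and
determinant $D$.
\end{lem}

\begin{proof}
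A torsion sheaf is a quotient of a sum of line bundles of large degree, so we
may assume that $F$ is a vector bundle of rank $\rho\ge1$. Let $r>\rho$ and let
$\cY$ be the stack of surjections $G\to F$, where $G$ is a vector bundle of rank
$r$ and degree $r\lambda$. Such a surjection is an extension of $F$ by a vector
bundle $N$. Hence $\cY$ is smooth of dimension
$-\chi(N,N)-\chi(F,N)=-\chi(G,N)$. The locus where $\det G\cong D$ is non-empty
and has codimension at most $g$. It suffices to show that for large $r$ the
locus where $G$ is not stable has codimension greater than $g$.

If $G$ is not stable, it has a semistable subbundle $G_1$ of slope at least
$\lambda$ and of rank $r_1$, with $0<r_1<r$. Let $F_1\subset F$ be its image,
and put $G_2=G/G_1$, $F_2=F/F_1$ and $N_i=\Ker(G_i\to F_i)$. On a quasi-compact
open subset of $\cY$ only finitely many numerical types of these sheaves occur,
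so we may fix one. Either $F_1=0$ or $\mu(F_1)\ge\lambda$. Thus $F_1$ varies in
finitely many Quot schemes, whose dimensions are bounded by a constant $c$
independent of $r$.

Given $F_1$, the surjections $G_i\to F_i$ form a stack of dimension
$-\chi(G_i,N_i)$, as above. Given these, $G$ is an extension of
$F\times_{F_2}G_2$ by $N_1$, whose restriction to the subsheaf $F_1$ is
identified with $G_1$. The quotient of $F\times_{F_2}G_2$ by $F_1$ is $G_2$, so
such extensions form a stack of dimension $-\chi(G_2,N_1)$. The locus under
consideration therefore has codimension at least $-\chi(G_1,N_2)-c$.

Put $\delta=\deg-\lambda\rk$ and $s=\rk N_2$. We have $\delta(G_1)\ge0$ and
$\delta(N_2)=-\delta(G_1)-\delta(F_2)$, so Riemann--Roch gives
\[
-\chi(G_1,N_2)=r_1s(g-1)+s\,\delta(G_1)-r_1\delta(N_2)\ \ge\ r_1s+r_1\delta(F_2).
\]
Let $\varepsilon$ be the inverse of the denominator of $\lambda$. If $F_2\ne0$,
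then $\delta(F_2)\ge\varepsilon$, and the right-hand side is at least
$\varepsilon(r_1+s)\ge\varepsilon(r-\rho)$. If $F_2=0$, it equals
$r_1(r-r_1)\ge r-1$. In both cases the codimension is at least
$\varepsilon(r-\rho)-c$, which exceeds $g$ for large $r$.
\end{proof}

To pass to $X$ we use cokernels of maps between sums of line bundles, a
classical source of bundles of rank at least $n$.

\begin{lem}\label{lem:extension}
Let $F$ be a coherent sheaf and $L$ a line bundle on $X$, and let $C\subset X$
be a smooth connected curve. Put $a=n+\max_x\dim (F\otimes k(x))$. Let
$V_C\to F|_C$ be a surjection from a vector bundle on $C$ of rank $r\ge a+n$ and
determinant $L|_C$. Then it is the restriction of a surjection $V\to F$ from a
vector bundle on $X$ with a resolution
\begin{equation}\label{eq:resolution}
0\to L^{-1}(-ap-bq)\to\cO(-p)^{a}\oplus\cO(-q)^{b}\to V\to0,
\qquad b=r+1-a .
\end{equation}
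Here $p$ can be any sufficiently large integer, and $q$ any integer which is
sufficiently large with respect to $p$.
\end{lem}

\begin{proof}
For large $p$ the sheaves $F(p)$ and $V_C(p)$ are globally generated, and both
$H^0(F(p))$ and $H^0(V_C(p))$ surject onto $H^0(F|_C(p))$. The fibre product of
these two maps surjects onto each factor. Choose $a$ general elements in it. By
the choice of $a$ they define a surjection $\cO(-p)^a\to F$, whose kernel we
call $N$. Since $r>a$, they also define a subbundle $\cO_C(-p)^a\subset V_C$.
The quotient $V_C/\cO_C(-p)^a$ has rank $b-1$, and the kernel $J$ of
$V_C\to F|_C$ surjects onto it. So for large $q$, adding $b$ general sections of
$J(q)$ gives a surjection
\[
\cO_C(-p)^a\oplus\cO_C(-q)^b\to V_C .
\]
Its kernel is the restriction of the inverse of $L'=L(ap+bq)$. Write
$(\sigma'_C,\sigma''_C)$ for the two components of its inclusion.

Let $N_C$ be the image of $N$ in $\cO_C(-p)^a$, which is the kernel of
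$\cO_C(-p)^a\to F|_C$. Then $\sigma'_C$ is a section of $N_C\otimes L'$. The
sheaves $N$ and $N_C$ do not depend on $q$, so for large $q$ this section lifts
to a section $\sigma'$ of $N\otimes L'$. As $b\ge n+1\ge2$, for large $q$ the
sheaf $\cI_C\otimes L'(-q)$ is globally generated and has no higher cohomology.
Thus $\sigma''_C$ lifts to a section $\sigma''$ of $L'(-q)^b$, and a general
lift has no zero outside $C$ because $b>n$. The section $(\sigma',\sigma'')$
vanishes nowhere, and we let $V$ be its cokernel. The map
$\cO(-p)^a\oplus\cO(-q)^b\to F$, taken to be zero on the second summand, induces
the required surjection.
\end{proof}

\begin{thm}\label{thm:existence}
Let $F$ be a coherent sheaf on $X$ with $\mu_{\min}(F)>\mu$, and let $P$ be a
torsion-free sheaf of homological dimension at most one. Either may be zero.
Then there are a vector bundle $V$ and a surjection
$(\phi,\psi)\colon V\to P\oplus F$ such that $\Ker\phi$ is a stable bundle of
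slope $\mu$.

Moreover, there are integers $a$, $l$ and $b\ge2$ such that $V$ can be chosen
with a resolution \eqref{eq:resolution}, where $L=(\det P)(l)$, for all
$q\gg p\gg0$. If $P$ is locally free, then $a,b,l$ depend only on $F$ and
$\rk P$.
\end{thm}

\begin{proof}
Let $C$ be a general complete intersection of divisors in
$|d_1H|,\dots,|d_{n-1}H|$, and put $d=d_1\cdots d_{n-1}$. Then $P$ is locally
free along $C$. We apply the Mehta--Ramanathan theorem
\cite[Theorem 7.2.1]{HL10} to the Harder--Narasimhan factors of the torsion-free
part of $F$. It allows us to choose the $d_i$ so that $\mu_{\min}(F|_C)>d\mu$
and $C$ has genus at least two. Take a large $r$ for which $l=r\mu/H^n$ is an
integer. By Lemma \ref{lem:curve} there is a surjection $E_C\to F|_C$ from a
stable bundle of rank $r$ and determinant $\cO_C(l)$.

Apply Lemma \ref{lem:extension} to $P|_C\oplus E_C\to(P\oplus F)|_C$. The kernel
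$E$ of the resulting surjection $\phi\colon V\to P$ is locally free by the
hypothesis on $P$. It has determinant $\cO(l)$, hence slope $\mu$, and
$E|_C\cong E_C$. By openness of stability, the restriction of $E$ to a general
complete intersection of the same type is stable. So $E$ is stable.
\end{proof}

\begin{cor}\label{cor:quotient}\leavevmode
\begin{enumerate}
\item Every coherent sheaf $F$ with $\mu_{\min}(F)>\mu$ is a quotient of a
stable bundle of slope $\mu$.
\item For every coherent sheaf $F$ of positive rank there is a stable bundle $G$
of slope $\mu$ with $\Ext^1(G,F)\ne0$.
\item Every class in $K_0(X)$ of rank zero and trivial determinant is the
difference of the classes of two stable bundles of slope $\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $P=0$. For (2), take both sheaves in Theorem \ref{thm:existence}
to be zero, and let $G=V$. The resolution gives an exact sequence
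\[
H^0(F(p))^a\oplus H^0(F(q))^b\to H^0(F(l+ap+bq))\to\Ext^1(G,F).
\]
As $q\to\infty$ the first two dimensions grow like $bcq^n$ and $b^ncq^n$, where
$c=\rk(F)H^n/n!$. Since $b^n>b$, the last group is non-zero for large $q$.

A class as in (3) has the form $[P]-[P']$, for vector bundles $P$ and $P'$ of
the same rank and determinant. Apply the theorem to both with $F=0$ and the same
$a,b,l,p,q$. Then $[V]=[V']$, so $[P]-[P']=[\Ker\phi']-[\Ker\phi]$.
\end{proof}

\section{Slope-semistable complexes}\label{sect:complexes}

For $A\in\Db(X)$ we write $A^\vee$ for the derived dual and put
\[
\Sing^+(A)=\bigcup_{i\ge1}\Supp\cH^i(A).
\]
By considering a minimal free resolution one sees that $A$ is a locally free
sheaf in degree zero exactly on the complement of
$\Sing^+(A)\cup\Sing^+(A^\vee)$. We say that $A$ is locally free at the points
of this complement.

\begin{defn}\label{def:semistable}
A complex $A\in\Db(X)$ has \emph{property $(T)$} if $\cH^i(A)=0$ for $i<0$ and
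$\cH^0(A)$ is torsion-free. It is a \emph{slope-semistable complex} of slope
$\mu$, or briefly a \emph{semistable complex}, if $A$ and $A^\vee$ have property
$(T)$ and $\cH^0(A)$ is zero or slope-semistable of slope $\mu$.
\end{defn}

Property $(T)$ is preserved by extensions. If $A$ has property $(T)$ and
$Y\subsetneq X$ is closed, then the local cohomology complex $\RG_Y(A)$ lies in
degrees $\ge1$. So for a sheaf $Q$ supported on $Y$ we have
\begin{equation}\label{eq:local}
\Hom(Q[-1],A)=\Hom(Q,\cH^1_Y(A)),\qquad \Hom(Q[-1],A[j])=0\ \text{ for } j<0 .
\end{equation}
We denote by $\bar\beta\colon Q\to\cH^1_Y(A)$ the map which corresponds to
$\beta\colon Q[-1]\to A$.

\begin{lem}\label{lem:codim}
If $A^\vee$ has property $(T)$, then $\cH^i(A)$ is supported in codimension at
least $i+1$ for all $i\ge1$.
\end{lem}

\begin{proof}
Let $y\in\Sing^+(A)$ be a point of codimension $d$, and let $i\ge1$ be maximal
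with $\cH^i(A)_y\ne0$. There is a non-zero map $A_y\to k(y)[-i]$. Its dual is a
non-zero element of $\Ext^{d-i}(k(y),A^\vee_y)$, so $d\ge i$. In particular
$k(y)$ is a torsion module, and property $(T)$ also excludes $d=i$.
\end{proof}

Thus a semistable complex is locally free outside codimension two. It follows
that semistable complexes are closed under extensions and direct summands, and
that duality exchanges the slopes $\mu$ and $-\mu$. A semistable complex $A$ of
rank zero lies in degrees $\ge1$, so $\Supp A=\Sing^+(A)$.

\begin{lem}\label{lem:orthogonal}
Let $A\in\Db(X)$ satisfy $\Hom(G,A[j])=0$ for all $j\le0$ and all stable bundles
$G$ of slope $\mu$. Then $A$ has property $(T)$. If also $\Hom(A,G[j])=0$ for
all such $j$ and $G$, then $A$ is a semistable complex.
\end{lem}

\begin{proof}
Suppose that the lowest cohomology sheaf $F=\cH^l(A)\ne0$ has degree $l\le0$.
Then $\Hom(G,F)=\Hom(G,A[l])=0$ for all $G$. By Corollary \ref{cor:quotient}(1),
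$F$ has no non-zero subsheaf with $\mu_{\min}>\mu$. So $F$ is torsion-free and
$\mu_{\max}(F)\le\mu$. If $l<0$, then $\Ext^1(G,F)$ injects into
$\Hom(G,A[l+1])=0$, which contradicts Corollary \ref{cor:quotient}(2). This
proves the first assertion.

Under the second hypothesis the same argument applies to $A^\vee$ and $-\mu$.
Outside codimension two, $\cH^0(A)$ and $\cH^0(A^\vee)$ are dual vector bundles.
If they are non-zero, the two bounds on their maximal slopes show that
$\cH^0(A)$ is semistable of slope $\mu$.
\end{proof}

\begin{defn}
A \emph{semibrick} is a class $\Sigma$ of non-zero objects of $\Db(X)$, closed
under isomorphism, such that for all $S,S'\in\Sigma$ one has $\Hom(S,S'[j])=0$
for $j<0$, and every non-zero morphism $S\to S'$ is an isomorphism. We write
$\langle\Sigma\rangle$ for the full subcategory of iterated extensions of
objects of $\Sigma$.
\end{defn}

The category $\langle\Sigma\rangle$ is abelian of finite length. Its simple
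objects are those of $\Sigma$, and its short exact sequences are the exact
triangles with terms in $\langle\Sigma\rangle$. This well-known fact follows by
applying \cite[Theorem A]{Jor22} to the finite subsets of $\Sigma$. In
particular $\langle\Sigma\rangle$ is closed under direct summands. Lemma
\ref{lem:orthogonal} gives the following.

\begin{cor}\label{cor:semistable}
A semibrick which contains all stable bundles of slope $\mu$ consists of
semistable complexes.
\end{cor}

The next lemma detects morphisms which factor through a torsion sheaf.

\begin{lem}\label{lem:composition}
Let $B$ and $S$ be semistable complexes which are locally free outside a closed
set $Y\subsetneq X$.
\begin{enumerate}
\item For $j\le0$, the group $\Hom(B,\RG_Y(S)[j])$ is the group of morphisms
$B\to S[j]$ which vanish on $X\setminus Y$.
\item Let $Q$ be a coherent sheaf supported on $Y$, and let
$\alpha\colon B\to Q[-1]$ and $\beta\colon Q[-1]\to S$ satisfy
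$\bar\beta\circ\cH^1(\alpha)\ne0$. Then $\beta\alpha\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $U=X\setminus Y$. In the exact sequence
\[
\Hom_U(B,S[j-1])\to\Hom(B,\RG_Y(S)[j])\to\Hom(B,S[j])\to\Hom_U(B,S[j])
\]
the first term vanishes, since $B$ and $S$ are sheaves on $U$. This proves (1).
In (2) the composite $B\to Q[-1]\to\RG_Y(S)$ is non-zero on $\cH^1$, and we
apply (1).
\end{proof}

We now show that the higher cohomology of one object of a semibrick bounds the
positivity of the torsion sheaves which map to any object of it.

\begin{lem}\label{lem:bound}
Let $B\in\Db(X)$, and let $Q$ be a coherent sheaf supported on $\Sing^+(B)$.
There is an integer $m_0$ with the following property. If $N$ is a complex of
quasi-coherent sheaves in degrees $\ge1$ with $\Hom(B,N[j])=0$ for all $j\le0$,
then $\Hom(Q(m),\cH^1(N))=0$ for all $m\ge m_0$.
\end{lem}

\begin{proof}
We use induction on $\dim Q$. The sheaf $Q$ has a finite filtration whose
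factors are twists of structure sheaves of subvarieties of its support. So we
may assume that $Q=\cO_W$, where $W$ is integral with generic point $\eta$. Let
$i\ge1$ be maximal with $\cH^i(B)_\eta\ne0$, and put $B'=B[i-1]$. The stalk of
$\mathcal{E}xt^0(B',\cO_W[-1])$ at $\eta$ is
$\Hom(\cH^1(B')_\eta,k(\eta))\ne0$. By Serre's theorems there are an integer $l$
and a morphism $\alpha\colon B'\to\cO_W(l)[-1]$ with $\cH^1(\alpha)\neq0$. The
image of $\cH^1(\alpha)$ is $\cJ(l)$ for a non-zero ideal $\cJ\subset\cO_W$.

A map $\cO_W(l)\to\cH^1(N)$ is the same as a morphism $\cO_W(l)[-1]\to N$. Its
composite with $\alpha$ lies in $\Hom(B,N[1-i])=0$, so the map vanishes on
$\cJ(l)$. Now let $m\ge l$ and $f\colon\cO_W(m)\to\cH^1(N)$. For every
$s\in H^0(\cO(m-l))$ the map $f\circ s$ vanishes on $\cJ(l)$. These sections
generate $\cO(m-l)$, so $f$ vanishes on $\cJ(m)$. Thus $f$ factors through
$(\cO_W/\cJ)(m)$. The sheaf $\cO_W/\cJ$ does not depend on $N$, and it is zero
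or of smaller dimension than $W$. We conclude by induction.
\end{proof}

\begin{prop}\label{prop:bound}
Let $\Sigma$ be a semibrick of semistable complexes, and let $B\in\Sigma$ have
support of positive dimension. For every coherent sheaf $Q$ supported on
$\Sing^+(B)$ there is an integer $m_0$ such that
\[
\Hom(Q(m)[-1],S)=0\qquad\text{for all } S\in\Sigma \text{ and } m\ge m_0 .
\]
\end{prop}

\begin{proof}
Given $S$, choose a closed set $Y\subsetneq X$ outside which $B$ and $S$ are
locally free, and put $N=\RG_Y(S)$. By Lemma \ref{lem:composition}(1) we have
$\Hom(B,N[j])=0$ for $j\le0$, unless $S\cong B$ and $B$ has rank zero. Apart
from this case, Lemma \ref{lem:bound} and \eqref{eq:local} give a bound
independent of $S$.

In the remaining case $B$ lies in degrees $\ge1$, and the group in question is
$\Hom(Q(m),\cH^1(B))$. It vanishes for large $m$ unless $\cH^1(B)$ contains a
skyscraper sheaf $\cO_x$. Suppose that it does, and let $i\ge1$ be maximal with
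$\cH^i(B)_x\ne0$. We obtain a composite $B\to\cO_x[-i]\to B[1-i]$ which is
non-zero on $\cH^i$. Hence $i=1$ and the composite is an isomorphism. Then $B$
is supported at $x$, contrary to the hypothesis.
\end{proof}

\section{Limits of stable bundles}\label{sect:limits}

By a DVR we mean a discrete valuation ring $R\supset k$ with residue field $k$.
We write $K$ for its fraction field, and $\cA_K$, $\cA_k$ for the derived fibres
of $\cA\in\Db(X_R)$. For $\cA,\cB\in\Db(X_R)$ the complex $R\Hom(\cA,\cB)$ is
perfect over $R$ and commutes with base change. Consequently a morphism
$\cA\to\cB$ which is not divisible by a uniformizer has non-zero special fibre,
and
\begin{equation}\label{eq:semicontinuity}
\Hom(\cA_K,\cB_K)\ne0\quad\Longrightarrow\quad\Hom(\cA_k,\cB_k)\ne0 .
\end{equation}

\begin{defn}
A \emph{limit} of a vector bundle $G$ on $X_{k(t)}$ is a complex $\cA_k$, where
$R$ is a DVR dominating $k[t]_{(t)}$ and $\cA\in\Db(X_R)$ satisfies
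$\cA_K\cong G_K$. A semibrick $\Sigma$ is \emph{$\mu$-complete} if it contains
all stable bundles of slope $\mu$, and every geometrically stable bundle of
slope $\mu$ on $X_{k(t)}$ has a limit in $\langle\Sigma\rangle$.
\end{defn}

If $\Sigma$ is $\mu$-complete, then $\Sigma^\vee=\{S^\vee : S\in\Sigma\}$ is
$(-\mu)$-complete.

\subsection{Bubbling along a given subvariety}\label{sect:family}
The following construction is an algebraic analogue of Taubes gluing
\cite{Tau82}. It is essential for us that the subvariety stays fixed while the
twist becomes arbitrarily large.

Let $Z\subset X$ be a smooth connected subvariety of codimension two, with
generic point $\zeta$. Let $m$ be an integer with $mH^n>\mu$, and put
$T_m=\cO_Z(m)$. Theorem \ref{thm:existence} gives a surjection
\[
(\phi,\psi)\colon V\to\cI_Z(m)\oplus\cO(m)
\]
such that $E_m=\Ker\phi$ is a stable bundle of slope $\mu$. On $X\times\A^1$ we
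consider the complex in degrees $0$ and $1$
\[
\cM=\big[\,V\xrightarrow{\ \phi+t\psi\ }\cO(m)\,\big]
\]
and the reflexive sheaf $\cE=\cH^0(\cM)$. The image of $\phi+t\psi$ is $\cJ(m)$,
where $\cJ=(\cI_Z,t)$. So for $t\neq0$, both $\cE$ and $\cM$ are the same vector
bundle. We denote its generic fibre over $k(t)$ by $G_m$.

The ideal $\cJ$ is flat over $\A^1$ and $\cJ/t\cJ\cong\cI_Z\oplus\cO_Z$. Hence
$\cE$ is flat, and its fibre $F$ at $t=0$ is the kernel of the surjection
$E_m\to T_m$ induced by $\psi$. This sheaf is slope-stable, so $G_m$ is
geometrically stable. The fibre $M$ of $\cM$ at $t=0$ has cohomology sheaves
$E_m$ and $T_m$. We thus have two limits of $G_m$, which sit in exact triangles
\begin{equation}\label{eq:triangles}
T_m[-1]\to F\to E_m,\qquad\qquad E_m\to M\to T_m[-1].
\end{equation}
Neither triangle splits. Indeed $F$ is a sheaf, and $M$ has Tor-amplitude in
$[0,1]$, whereas the derived fibre of $T_m[-1]$ at a point of $Z$ has cohomology
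in degree $-1$.

We compare an arbitrary limit with these two, as in the usual proof of
separatedness for stable sheaves \cite{Lan75}.

\begin{lem}\label{lem:limit}
Let $\Sigma$ be a semibrick of semistable complexes which contains $E_m$.
Suppose that $G_m$ has a limit in $\langle\Sigma\rangle$.
\begin{enumerate}
\item There are $S',S''\in\Sigma$ and non-zero morphisms $S''\to T_m[-1]$ and
$T_m[-1]\to S'$.
\item There is an object $B$ of $\Sigma$ or of $\Sigma^\vee$ with
$Z\subset\Sing^+(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A=\cA_k\in\langle\Sigma\rangle$ be the limit, with $\cA\in\Db(X_R)$.

(1) By \eqref{eq:semicontinuity} we have $\Hom(M,A)\ne0$. So there is a non-zero
morphism $M\to S'$ with $S'\in\Sigma$. If the composite $E_m\to M\to S'$ were
non-zero, it would be an isomorphism and would split the second triangle in
\eqref{eq:triangles}. Hence $M\to S'$ factors through $T_m[-1]$. Similarly
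$\Hom(A,F)\ne0$ gives a non-zero morphism $S''\to F$. It factors through
$T_m[-1]$, because the first triangle does not split.

(2) Suppose not. Then every object of $\Sigma$ is locally free at $\zeta$. So
the semistable complex $A$ is locally free outside a closed set $Y\subset X$ of
codimension at least two which does not contain $\zeta$. View $Y$ inside the
special fibre of $X_R$. Then $\cA$ is a vector bundle on $U=X_R\setminus Y$.

Multiply the isomorphism $\cE_K\cong\cA_K$ by a power of a uniformizer so that
it is regular and non-vanishing at the generic point of the special fibre. It
then extends to a morphism $u\colon\cE_R\to\cA$ on $U$. On the special fibre,
$u$ is a non-zero map from the stable sheaf $F$ to a semistable sheaf of the
same rank and slope, defined outside codimension two. So it is generically an
isomorphism there, and $u$ is an isomorphism at all points of codimension one of
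$U$. The sheaf $\cE_R$ is reflexive, being the kernel of a map of vector
bundles. Therefore $u$ is an isomorphism on $U$, and $F$ is locally free at
$\zeta$. This is false, since $F^{**}/F=T_m$.
\end{proof}

\subsection{Classification of complete semibricks}

\begin{thm}\label{thm:categories}
If $n\ge3$, there is no $\mu$-complete semibrick. If $n=2$, there is exactly
one. It consists of the stable bundles of slope $\mu$ and the objects
$\cO_x[-1]$, where $x$ runs through the closed points of $X$.
\end{thm}

\begin{proof}
Let $\Sigma$ be $\mu$-complete. It consists of semistable complexes by Corollary
\ref{cor:semistable}, so Lemma \ref{lem:limit} applies to all the families of
Section \ref{sect:family}.

Suppose that $n\ge3$, and let $Z$ be a smooth complete intersection of
codimension two. By Lemma \ref{lem:limit}(2), after possibly replacing
$(\Sigma,\mu)$ by $(\Sigma^\vee,-\mu)$, there is $B\in\Sigma$ with
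$Z\subset\Sing^+(B)$. Since $\dim Z>0$, Proposition \ref{prop:bound} applies to
$B$ and $Q=\cO_Z$. For large $m$ it gives $\Hom(T_m[-1],S)=0$ for all
$S\in\Sigma$. This contradicts Lemma \ref{lem:limit}(1) for the bundle $G_m$.

Suppose that $n=2$, and take $Z=\{x\}$. Lemma \ref{lem:limit}(1) gives non-zero
morphisms $\alpha\colon S''\to\cO_x[-1]$ and $\beta\colon\cO_x[-1]\to S'$. By
Lemma \ref{lem:codim} the complex $S''$ lies in degrees $\le1$, so
$\cH^1(\alpha)$ is surjective. By Lemma \ref{lem:composition}(2) the composite
$\beta\alpha$ is non-zero, hence an isomorphism. So $S''$ is a direct summand of
$\cO_x[-1]$, and $\cO_x[-1]\in\Sigma$.

Any other $S\in\Sigma$ satisfies $\Hom(S,\cO_x[-1])=0$ and
$\Hom(\cO_x[-1],S)=0$ for all $x$. The first condition makes $S$ a semistable
sheaf, and the second makes it locally free. The first step of a Seshadri
filtration of $S$ is saturated in $S$, so it is a stable bundle of slope $\mu$.
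Its inclusion in $S$ must be an isomorphism. Thus $\Sigma$ is as stated.

Conversely, these objects form a semibrick, and their iterated extensions
include all semistable torsion-free sheaves of slope $\mu$. The semibrick is
$\mu$-complete by Langton's theorem \cite{Lan75}.
\end{proof}

On a threefold two of our families already give a contradiction.

\begin{prop}\label{prop:two}
Let $n=3$, and let $Z$ and $m$ be as in Section \ref{sect:family}. Let $\Sigma$
be a semibrick of semistable complexes such that $E_m$ and $E_{m+1}$ lie in
$\langle\Sigma\rangle$. Then $G_m$ and $G_{m+1}$ do not both have limits in
$\langle\Sigma\rangle$.
\end{prop}

\begin{proof}
We first note that a stable bundle $E\in\langle\Sigma\rangle$ lies in $\Sigma$.
By stability, exactly one factor of a composition series of $E$ has positive
rank. If $S\in\Sigma$ has rank zero, then $S$ and $S^\vee$ lie in degrees
$\ge1$, so $\Hom(E,S)=\Hom(S,E)=0$. Thus the first and the last factor both have
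positive rank, and $E$ is simple.

Suppose that both limits exist. Lemma \ref{lem:limit}(1) gives $S',S''\in\Sigma$
and non-zero morphisms
\[
\alpha\colon S''\to T_m[-1],\qquad \beta\colon T_{m+1}[-1]\to S'.
\]
Say that a semibrick has property $(+)$ if $Z\subset\Sing^+(B)$ for one of its
objects $B$. Assume that $\Sigma$ has $(+)$. Proposition \ref{prop:bound} with
$Q=\cO_x$ gives $\Hom(\cO_x[-1],S')=0$ for all closed points $x\in Z$. A
non-zero proper quotient of a line bundle on the curve $Z$ contains some
$\cO_x$, so $\bar\beta$ is injective by \eqref{eq:local}. In particular $\beta$
is non-zero at $\zeta$. Its dual is a non-zero map
$(S')^{\vee}_\zeta\to k(\zeta)[-1]$, so $\Sigma^\vee$ has $(+)$.

The dual of $T_m[-1]$ is again a line bundle on $Z$ placed in degree one. We may
therefore apply the same argument to $\alpha^\vee$. It shows that if
$\Sigma^\vee$ has $(+)$, then $\alpha$ is non-zero at $\zeta$ and $\Sigma$ has
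$(+)$. By Lemma \ref{lem:limit}(2) one of the two semibricks has $(+)$, hence
both do. So $\bar\beta$ is injective and $\alpha$ is non-zero at $\zeta$. As
$S''_\zeta$ lies in degrees $\le1$, the map $\cH^1(\alpha)$ is non-zero.

Let $s\colon T_m[-1]\to T_{m+1}[-1]$ be multiplication by a non-zero section of
$\cO_Z(1)$. By Lemma \ref{lem:composition}(2) the composite $\beta s\alpha$ is
non-zero, hence an isomorphism. Then $\alpha$ and $s\alpha$ are split
monomorphisms into indecomposable objects, so they are isomorphisms. This makes
$s$ an isomorphism, which is absurd.
\end{proof}

\section{Modular compactifications}\label{sect:stacks}

In this section $k$ has characteristic zero. Let $\cD_X$ be the stack of perfect
complexes on $X$ without negative self-extensions. It is algebraic and locally
of finite type \cite{Lie06}. It has separated diagonal, and its automorphism
groups $\Aut(A)=\End(A)^\times$ are affine. For an open substack $\cU$ we write
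$\cU_\gamma$ for its open and closed part of numerical class $\gamma$.

\begin{defn}\label{def:compactification}
A \emph{modular compactification} of the polystable bundles of slope $\mu$ is an
open substack $\cU\subset\cD_X$ with the following properties.
\begin{enumerate}
\item Every stable bundle of slope $\mu$ is a closed point of $\cU$.
\item A direct sum $A\oplus A'$ lies in $\cU(k)$ if and only if $A$ and $A'$ do.
\item Every $\cU_\gamma$ has a proper good moduli space in the sense of
\cite{Alp13}.
\end{enumerate}
\end{defn}

\begin{rmk}
Closedness in (1) prevents the moduli space of bundles from being contracted.
For instance, on $\mathbb{P}^2$ the stack of complexes
$\cO(-1)^a\to\cO^b\to\cO(1)^c$ contains all semistable bundles of slope zero and
satisfies (2) and (3), but its good moduli spaces are points.
\end{rmk}

Let $\cU\subset\cD_X$ be an open substack with a proper good moduli space. We
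will use the following facts.
\begin{itemize}
\item[(a)] $\cU$ is of finite type, so every $k$-point specializes to a closed
point. A closed point has a reductive automorphism group
\cite[Proposition 12.14]{Alp13}.
\item[(b)] $\cU$ is universally closed over $k$ \cite[Theorem 4.16]{Alp13}. By
the valuative criterion, every bundle in $\cU(k(t))$ has a limit in $\cU(k)$,
cf.\ \cite[Appendix A]{AHLH23}.
\item[(c)] $\cU$ is $\Theta$-reductive \cite[Theorem A]{AHLH23}. This means that
for a DVR $R$ every morphism $\Theta_R\setminus\{0\}\to\cU$ extends to
$\Theta_R=[\A^1_R/\G_m]$.
\end{itemize}
If $P$ is a closed point, then $\End(P)$ is semisimple by (a), since its radical
defines a connected unipotent normal subgroup of $\Aut(P)$. So the
indecomposable summands of $P$ form a semibrick, which we denote by $\Sigma_P$.

\begin{lem}\label{lem:isotrivial}
Let $\Sigma$ be a semibrick, $R$ a DVR and $A\in\Db(X)$. Suppose that
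$\cA\in\Db(X_R)$ satisfies $\cA_K\cong A_K$ and $\cA_k\in\langle\Sigma\rangle$.
Then $A\in\langle\Sigma\rangle$. In particular, if $A\in\cU(k)$ specializes to a
closed point $P$, then $A\in\langle\Sigma_P\rangle$.
\end{lem}

\begin{proof}
We may assume that $A\ne0$, and we use induction on the length of $\cA_k$. By
\eqref{eq:semicontinuity} we have $\Hom(\cA_k,A)\ne0$. So there is a non-zero
morphism $f\colon S\to A$ with $S\in\Sigma$. Let $\pi$ be a uniformizer, and let
$j$ be the least integer such that $\pi^jf_K$ extends to a morphism
$S_R\to\cA$. An extension is not divisible by $\pi$. Its special fibre is
therefore non-zero, and so is a monomorphism in $\langle\Sigma\rangle$. The cone
of $S_R\to\cA$ has generic fibre $\mathrm{Cone}(f)_K$, and its special fibre
lies in $\langle\Sigma\rangle$ and has smaller length. By induction
$\mathrm{Cone}(f)\in\langle\Sigma\rangle$, and hence $A\in\langle\Sigma\rangle$.

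The last assertion follows, since a specialization between $k$-points of a stack
of finite type is realized over a DVR.
\end{proof}

\begin{prop}\label{prop:stackToCategory}
Let $\cU$ be a modular compactification, and let $\Sigma$ be the class of
indecomposable objects which are closed points of $\cU$. Then $\Sigma$ is a
$\mu$-complete semibrick, and $\cU(k)$ consists of the objects of
$\langle\Sigma\rangle$.
\end{prop}

\begin{proof}
By scaling extension classes, an iterated extension of objects of a semibrick
specializes in $\cD_X$ to the direct sum of its factors.

Let $S,S'\in\Sigma$. Then $S\oplus S'\in\cU(k)$ specializes to a closed point
$P$. By Lemma \ref{lem:isotrivial}, $S$ and $S'$ lie in
$\langle\Sigma_P\rangle$. The direct sum of the composition factors of $S$ lies
in $\cU$ by property (2), and it is a specialization of $S$. Since $S$ is closed
and indecomposable, we get $S\in\Sigma_P$. Likewise $S'\in\Sigma_P$. Hence
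$\Sigma$ is a semibrick.

Every direct summand of a closed point $P$ is closed. Indeed, if $P=S\oplus P'$
and $S$ specializes to $S_0\in\cU(k)$, then $P$ specializes to
$S_0\oplus P'\in\cU(k)$. So $P\cong S_0\oplus P'$, and $S_0\cong S$ by the
Krull--Schmidt theorem. Thus $\Sigma_P\subset\Sigma$, and Lemma
\ref{lem:isotrivial} shows that $\cU(k)\subset\langle\Sigma\rangle$. Conversely,
an object of $\langle\Sigma\rangle$ specializes to a direct sum of objects of
$\Sigma$, so it lies in the open substack $\cU$. Finally, $\Sigma$ is
$\mu$-complete by property (1) and fact (b).
\end{proof}

\begin{thm}\label{thm:main}
If $n\ge3$, the polystable bundles of slope $\mu$ have no modular
compactification. If $n=2$, they have exactly one. It is the stack of complexes
$A$ in degrees $0$ and $1$ such that $\cH^1(A)$ has finite length and $\cH^0(A)$
is zero or slope-semistable of slope $\mu$.
\end{thm}

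\begin{proof}
An open substack of $\cD_X$ is determined by its $k$-points. So non-existence
and uniqueness follow from Proposition \ref{prop:stackToCategory} and Theorem
\ref{thm:categories}. Existence for $n=2$ is known. The complexes in the
statement are the semistable objects of one phase on the vertical wall, and the
stable bundles are stable objects \cite[Proposition 2.2]{Taj23}. They form an
open substack whose parts have proper good moduli spaces, with the polystable
objects as closed points, see \cite[Section 7]{AHLH23} and
\cite[Section 3]{Taj23}.
\end{proof}

On threefolds the compatibility with direct sums can be replaced by a condition
on the boundary objects.

\begin{thm}\label{thm:threefold}
Let $n=3$. There is a class $\gamma$ of slope $\mu$ such that no open substack
$\cU\subset\cD_X$ which contains $\SLF$ and consists of semistable complexes has
a proper good moduli space.
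\end{thm}

\begin{proof}
Fix $Z$ and $m$ as in Section \ref{sect:family}, and let $\gamma$ be the class
of the polystable bundle
\[
G=(E_m)_{k(t)}\oplus (E_{m+1})_{k(t)}\oplus G_m\oplus G_{m+1}.
\]
Suppose that $\cU$ has a proper good moduli space. By (b), $G_K$ extends to an
$R$-point of $\cU$ for some DVR $R$ dominating $k[t]_{(t)}$. Let $\G_m$ act on
the four summands with distinct weights. This defines a morphism
$\Theta_K\to B\G_{m,K}\to\cU$, which glues with the $R$-point to a morphism
$\Theta_R\setminus\{0\}\to\cU$. We extend it by (c) and restrict it to
$B\G_{m,R}$. The result is an object $\cA\in\cU(R)$ with a $\G_m$-action, whose
generic fibre is $G_K$ with the given action.

The weight decomposition of $\cA$ writes $\cA_k$ as a direct sum of limits of
the four summands of $G$. Let $P$ be a closed point to which $\cA_k$
specializes. Then $\Sigma_P$ consists of semistable complexes, and by Lemma
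\ref{lem:isotrivial} the four limits lie in $\langle\Sigma_P\rangle$. The same
lemma, applied to the two constant summands, shows that $E_m$ and $E_{m+1}$ lie
in $\langle\Sigma_P\rangle$. This contradicts Proposition \ref{prop:two}.
\end{proof}

\section{Bridgeland stability conditions}\label{sect:Bridgeland}

By a stability condition $\sigma=(Z_\sigma,\cP)$ we mean a locally finite one in
the sense of \cite{Bri07}, with central charge $Z_\sigma\colon K_0(X)\to\C$. We
do not assume that $\sigma$ is numerical or has the support property, nor that
skyscraper sheaves are stable. Such a $\sigma$ is not known to have moduli
spaces, so we argue directly. Toda observed that the standard heart does not
underlie a stability condition in dimension at least two, because the central
charge would have to be real on too many torsion sheaves
\cite[Lemma 2.7]{Tod09}. We meet a similar obstruction in codimension two.

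\begin{thm}\label{thm:Bridgeland}
If $n\ge3$, there is no stability condition on $\Db(X)$ for which all stable
bundles of slope $\mu$ are $\sigma$-stable of the same phase.
\end{thm}

\begin{proof}
Suppose that $\sigma$ exists. After a rotation the common phase is zero. The
$\sigma$-stable objects of phase zero form a semibrick $\Sigma$ with
$\langle\Sigma\rangle=\cP(0)$, and they are semistable complexes by Corollary
\ref{cor:semistable}. Lemma \ref{lem:orthogonal} applies to the objects of
$\cP(<0)$, and with slope $-\mu$ to the duals of the objects of $\cP(>0)$.
Therefore the objects of $\cP(\le0)$ and the duals of the objects of $\cP(\ge0)$
have property $(T)$.

Let $N\in\Db(X)$ be supported in codimension at least two. We claim that the
same holds for its Harder--Narasimhan factors, and that their phases are
integers. Consider an exact triangle $N'\to N\to N''$ with $N'\in\cP(\ge0)$ and
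$N''\in\cP(\le0)$. Outside codimension two we have $N''\cong N'[1]$. There $N''$
lies in degrees $\ge0$, while $N'$ lies in degrees $\le0$ by Lemma
\ref{lem:codim}. So $N'$ and $N''$ vanish outside codimension two. Applying this
to the shifts of $N$, we see that for every $j\in\Z$ the parts of $N$ in
$\cP(j)$ and in $\cP((j,j+1))$ are supported in codimension at least two. Their
classes have rank zero and trivial determinant, so their central charges are
real by Corollary \ref{cor:quotient}(3). Hence the parts in $\cP((j,j+1))$
vanish, which proves the claim.

Let $Z$ be a subvariety of codimension two. By the claim, $\cO_Z$ is an iterated
extension of shifts of objects of $\Sigma$ of rank zero. One of them, say $B$,
satisfies $Z\subset\Supp B=\Sing^+(B)$. Put $N=\cO_Z(m)[-1]$ with $m$ large. By
Proposition \ref{prop:bound} and \eqref{eq:local} we have $\Hom(N,S[j])=0$ for
all $S\in\Sigma$ and $j\le0$. The smallest phase of $N$ is an integer, so it is
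at least one. Thus $\cO_Z(m)[-2]\in\cP(\ge0)$. By Lemma \ref{lem:codim} its
second cohomology sheaf is supported in codimension at least three, which is a
contradiction.
\end{proof}

\end{document}
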